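\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\conn}{\mathsf{Conn}}
\newcommand{\stconn}{\mathsf{stConn}}
\newcommand{\bip}{\mathsf{Bip}}
\newcommand{\bpm}{\mathsf{BPM}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\row}{row}

\title{An optimal number-on-the-forehead lower bound for graph connectivity via Young symmetrizers}
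\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the deterministic number-on-the-forehead communication complexity of graph connectivity for every constant number of players: on $n$-vertex graphs it is $\Theta(n\log n)$. The same holds for $s$--$t$ connectivity and bipartiteness, and the lower bound also holds for bipartite perfect matching. For two players the result is due to Hajnal, Maass and Tur\'an~\cite{HMT88}. For three or more players we know of no earlier bound beyond the $\Omega(n)$ that follows from generalized inner product. With $k\le(1-\delta)\log n$ players our lower bound is $\Omega(n\log n/(k^22^k))$, and it extends to randomized protocols of very small error. The proof shows that connectivity correlates with the Young symmetrizer of a square, and that this symmetrizer, evaluated on a long interleaved product of permutations, has tiny discrepancy on cylinder intersections.
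\end{abstract}

\section{Introduction}

Graph connectivity was among the first problems studied in communication complexity~\cite{BFS86,HMT88}. The edges of an $n$-vertex graph are divided between two players, who must decide whether the graph is connected. One of them can send a spanning forest, at a cost of $O(n\log n)$ bits. Reductions from the standard hard problems give only $\Omega(n)$, so the question has always been whether the players must pay for the names of the vertices.

Hajnal, Maass and Tur\'an~\cite{HMT88} showed that two deterministic players must. Their $\Omega(n\log n)$ bound covers connectivity, $s$--$t$ connectivity and bipartiteness, and comes from the rank of a matrix indexed by set partitions (see also~\cite{LS93}). Raz and Spieker~\cite{RS95} proved a nondeterministic lower bound of $\Omega(n\log\log n)$. Very recently Zhang~\cite{Zha26} raised this to $\Omega(n\log n)$, and obtained $\Omega(n\log\min\{1/\ve,n\})$ for two-party randomized protocols of error $\ve$. Connectivity has also been studied with many players who each see only their own edges~\cite{PVZ16}.

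The strongest of the standard multiparty models is the number-on-the-forehead model of Chandra, Furst and Lipton~\cite{CFL83}. Here the edges are divided into $k$ sets, and each player sees all the sets but one. When $k\geq 3$, every edge is known to several players and transcripts no longer correspond to rectangles. The two-party arguments above all depend on rectangles and do not apply. One can still draw a branching program for generalized inner product as a graph, which gives $\Omega(n/(k4^k))$ by the theorem of Babai, Nisan and Szegedy~\cite{BNS92}. As far as we know, this was the best available bound, and it was open whether a third player removes the logarithmic factor.

A related line of work concerns interleaved products in finite groups~\cite{MV13,Sha16,GV19,DV23,DLV24}. Each player has $\ell$ group elements on the forehead, the elements are multiplied in round-robin order, and the players must distinguish two given values of the product. Gowers and Viola~\cite{GV19} proved tight multiparty bounds over $\mathrm{SL}(2,q)$ for constant $k$, and Derksen, Lee and Viola~\cite{DLV24} improved the dependence on $k$ exponentially. A product of permutations of $m$ points is naturally a layered graph, so these results look relevant to connectivity. However, two given permutations can be told apart by following a single point, at a cost of $O(\log m)$ bits per layer. A tight bound for connectivity needs $\Omega(m\log m)$ bits per layer.

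\subsection{Our result}

Let $\conn_n$, $\stconn_n$ and $\bip_n$ denote connectivity, $s$--$t$ connectivity and bipartiteness of $n$-vertex graphs. We write $\sD_k$ for deterministic $k$-player number-on-the-forehead complexity, and $\sR_{k,\ve}$ for its public-coin version with error $\ve$.

\begin{theorem}[connectivity on the forehead]\label{thm:main}
Fix $\delta\in(0,1)$ and let $f$ be one of $\conn_n$, $\stconn_n$, $\bip_n$. For $2\le k\le(1-\delta)\log n$ and $\ve\le 2^{-n^{\delta}}$,
\[
\Omega\!\left(\frac{n\log n}{k^2\,2^k}\right)\ \le\ \sR_{k,\ve}(f)\ \le\ \sD_k(f)\ \le\ O\!\left(\frac{n\log n}{k}\right),
\]
where the implied constants depend only on $\delta$. In particular, $\sD_k(f)=\Theta(n\log n)$ for every constant $k\ge2$.
\end{theorem}

The hard instances have maximum degree three, and the vertex pairs that may appear on each forehead are disjoint and fixed in advance. For larger error the bound weakens gradually.

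\begin{corollary}[dependence on the error]\label{cor:error}
For every constant $k\geq 2$ there is $\ve_k>0$ such that, for $f$ as above and $0<\ve\le\ve_k$,
\[
\sR_{k,\ve}(f)=\Omega\bigl(n\cdot\min\{\log\log(1/\ve),\ \log n\}\bigr).
\]
\end{corollary}

Thus protocols that succeed with probability $1-1/n$ already need $\Omega(n\log\log n)$ bits. We also obtain a superlinear bound for $\bpm_n$, the problem of deciding whether a bipartite graph with $n$ vertices on each side has a perfect matching.

\begin{corollary}[perfect matching]\label{cor:bpm}
The lower bounds of Theorem~\ref{thm:main} and Corollary~\ref{cor:error} hold for $\bpm_n$.
\end{corollary}

This is within a factor $\log n$ of optimal for constant $k$, since two of the players can run the $O(n\log^2n)$-bit protocol of Blikstad et al.~\cite{BBE22}.

We leave two questions open. Our proof gives nothing superlinear for constant error. We also do not determine the dependence on $k$: the loss of $2^k$ comes from the box-norm inequality, as it does in other applications of the method of~\cite{BNS92}.

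\subsection{Our techniques}

Our graph is a long sequence of perfect matchings between layers of $m=q^2$ vertices, with the matchings placed on the $k$ foreheads in turn. Layered graphs of this kind are common in lower bounds for connectivity (e.g.,~\cite{AN21,Zha26}). We view each layer as a $q\times q$ square and connect up every row of the first and last layers. Whether the graph is connected then depends only on the product $w$ of the matchings.

We use the generalized discrepancy method~\cite{Kla07,She11,LS09,CA08}. It asks for a signed measure that correlates with connectivity and is nearly balanced on every cylinder intersection. We take $w=rc$, where $r$ is a random permutation within the rows and $c$ is a random permutation within the columns, and we attach the sign of $c$. This is the Young symmetrizer of the square. Its correlation with connectivity can be computed exactly by inclusion--exclusion over set partitions, the tool that also underlies the two-party rank bound~\cite{HMT88,LS93}. The correlation is small, about $m^{-\Theta(m)}$, but it does not depend on the number of layers.

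The discrepancy, in contrast, decays with every layer. What makes it decay fast enough is that the symmetrizer is supported on a single irreducible representation $V$, of dimension $d=m^{\Omega(m)}$. The small representations of the symmetric group, which correspond to following a few points, are absent.

As in~\cite{GV19,DLV24}, the box-norm inequality reduces the discrepancy to a product of $k$ averaging operators. These act on $2^k$ copies of $V$, one for each vertex of the cube $\{0,1\}^k$, and the $j$th operator makes a vector invariant on the two facets perpendicular to direction $j$. We need the product to have norm $d^{-\Omega(1/k)}$, and we have no useful lower bound on the dimensions of the other representations that occur in tensor powers of $V$.

The main step is a principle akin to monogamy of entanglement. Suppose that a vector is invariant on one face of the cube and involves only small representations on another face. Then it involves, up to a small error, only moderately small representations on the intersection of the two faces. Applying this $k-1$ times takes us from a facet down to a single vertex. The only representation there is $V$, which is large, so nothing but the error terms can survive.

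\section{Preliminaries}

Logarithms are to base $2$, and permutations are composed from right to left.

\paragraph*{Communication complexity:}
Let $f:X_1\times\dots\times X_k\to\{0,1\}$. Player $j$ sees every coordinate of the input $x=(x_1,\dots,x_k)$ except $x_j$. The players write bits on a blackboard, and the last bit written is the output. The cost of a protocol is the number of bits written in the worst case. A public-coin protocol is a distribution over deterministic protocols. It has error $\ve$ if on every input it is wrong with probability at most $\ve$. For a graph problem, $x_j$ is a set $E_j$ of edges on the vertex set $[n]$, and the input graph has edge set $E_1\cup\dots\cup E_k$. See~\cite{KN97} for background.

\paragraph*{The discrepancy bound:}
A \emph{cylinder intersection} is a set $W=W_1\cap\dots\cap W_k$ of inputs, where membership in $W_j$ does not depend on $x_j$. We need two standard facts.

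\begin{fact}[\cite{BNS92}]\label{fact:cyl}
The set of inputs accepted by a deterministic protocol of cost $b$ is a disjoint union of at most $2^b$ cylinder intersections.
\end{fact}

\begin{fact}[box-norm inequality~\cite{BNS92,CT93,Raz00}]\label{fact:box}
For every real function $F$ on $X_1\times\dots\times X_k$ and every cylinder intersection $W$,
\[
\Bigl|\E_x\bigl[F(x)\mathbf 1_W(x)\bigr]\Bigr|^{2^k}\le \E_{x^0,x^1}\ \prod_{\omega\in\{0,1\}^k}F(x^\omega).
\]
Here $x,x^0,x^1$ are independent uniform inputs and $x^\omega=(x_1^{\omega_1},\dots,x_k^{\omega_k})$.
\end{fact}

\paragraph*{Representation theory:}
The following material can be found in~\cite[Lectures 1--4]{FH91}. All representations are finite-dimensional and unitary, and $\|\cdot\|$ is the operator norm. Let $\Gamma$ be a finite group with $K$ irreducible representations up to isomorphism. We write $d_\nu$ and $\chi_\nu$ for the dimension and character of an irreducible $\nu$.

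For a representation $\pi$ and a set $\Lambda$ of irreducibles, let $\pi[\Lambda]$ be the orthogonal projector onto the sum of the isotypic components of $\pi$ whose types lie in $\Lambda$. Explicitly,
\[
\pi[\Lambda]=\sum_{\nu\in\Lambda}d_\nu\E_g\bigl[\overline{\chi_\nu(g)}\,\pi(g)\bigr].
\]
This projector commutes with every $\pi(g)$. On an invariant subspace it restricts to the corresponding projector of that subspace. If $\Lambda$ contains just the trivial representation, it equals $\E_g\pi(g)$.

If $\pi$ is irreducible of dimension $d$, Schur's lemma gives $\E_g\pi(g)^{-1}X\pi(g)=(\tr X/d)\,I$ for every operator $X$. If $\pi$ and $\pi'$ are irreducible, then $(g,h)\mapsto\pi(g)\otimes\pi'(h)$ is an irreducible representation of $\Gamma\times\Gamma$.

Now let $m=q^2$ and let $S_m$ act on the square $[q]\times[q]$. Let $\cR$ be the subgroup that maps each row to itself, and $\cC$ the subgroup that maps each column to itself. Since $\cR\cap\cC$ is trivial, the products $rc$ with $r\in\cR$ and $c\in\cC$ are distinct. The \emph{Young symmetrizer} of the square is the function $y$ on $S_m$ with $y(rc)=\sgn(c)$ for such products and $y=0$ elsewhere.

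\begin{fact}\label{fact:young}
Let $q\ge36$. The group $S_m$ has $K\le16^q$ irreducible representations. One of them, $\rho$, has a real character $\chi$ and a dimension $d$ such that $q^{m/2}\le d\le q^m$ and
\begin{equation}\label{eq:young}
y(h)=\frac{d}{m!}\sum_{g\in S_m}y(g)\,\chi(g^{-1}h)\qquad\text{for all }h\in S_m.
\end{equation}
\end{fact}

To see this, note that $K$ is the number of partitions of the integer $m$, which is at most $e^{\pi\sqrt{2m/3}}\le 16^q$ \cite[Chapter 14]{Apo76}. Let $\rho$ be the irreducible representation of square shape. All characters of $S_m$ are real. In the group algebra, $y$ generates a left ideal isomorphic to $\rho$ \cite[Theorem 4.3]{FH91}. Hence $y$ is unchanged on multiplication by the central idempotent of $\rho$, which is~\eqref{eq:young}. Every hook of the square has length less than $2q$, so the hook length formula gives $d\ge m!/(2q)^m\ge(q/2e)^m\ge q^{m/2}$. Finally, $d^2\le m!\le q^{2m}$.

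\section{The discrepancy bound for connectivity}

Throughout this section, $k\ge2$, $q$ is an even integer with $q\ge\max\{36,4k\}$, and $m=q^2$. Let $\ell$ be a positive integer, to be fixed later. The forehead of player $j$ holds a sequence $x_j=(x_{j,1},\dots,x_{j,\ell})$ of elements of $S_m$. List all $k\ell$ permutations in round-robin order, as $a_{(i-1)k+j}=x_{j,i}$, and put
\[
w(x)=a_1a_2\cdots a_{k\ell}=\prod_{i=1}^{\ell}x_{1,i}\,x_{2,i}\cdots x_{k,i}.
\]
For $n\ge(k\ell+3)m$, we build an $n$-vertex graph $G(x)$ as follows.
\begin{enumerate}
\item Take disjoint copies $Z_0,\dots,Z_{k\ell}$ of $[q]\times[q]$, called layers. For each $p\in[k\ell]$ and each point $z$, join $z\in Z_p$ to $a_p(z)\in Z_{p-1}$. These edges go on the forehead that holds $a_p$.
\item In every row of $Z_0$ and of $Z_{k\ell}$, join each two consecutive points by a path of length two through a new vertex. This uses fewer than $2m$ new vertices.
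\item Put any unused vertices on a path attached to the point $(1,1)$ of $Z_{k\ell}$.
\end{enumerate}
The edges of steps 2 and 3 do not depend on $x$, and we give them to the first forehead. Let $s$ and $t$ be the first points of rows $1$ and $2$ of $Z_0$. The edge set on forehead $j$ depends only on $x_j$, so a protocol for a property of $G(x)$ is also a protocol on the input $x$.

The hard distribution $\mu$ is sampled in two steps.
\begin{enumerate}
\item Choose $r\in\cR$ and $c\in\cC$ independently and uniformly.
\item Choose $x$ uniformly among the inputs with $w(x)=rc$.
\end{enumerate}
The support of $\mu$ splits into the sets
\[
U_+=\{x: y(w(x))=1\}\qquad\text{and}\qquad U_-=\{x:y(w(x))=-1\}.
\]
For a real function $F$ of the input, define
\[
\Delta(F)=\sum_{x\in U_+}\mu(x)F(x)-\sum_{x\in U_-}\mu(x)F(x).
\]
Clearly $|\Delta(F)|\le\max_x|F(x)|$. Every permutation has the same number of preimages under $w$, so with $x$ uniform we also have
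\begin{equation}\label{eq:delta}
\Delta(F)=\E_{r,c}\Bigl[\sgn(c)\,\E_x\bigl[F(x)\mid w(x)=rc\bigr]\Bigr]=\frac{m!}{|\cR||\cC|}\,\E_x\bigl[y(w(x))F(x)\bigr].
\end{equation}

Most of the work goes into the following lemma, which says that no cylinder intersection can separate $U_+$ from $U_-$.

\begin{lemma}\label{lem:disc}
Every cylinder intersection $W$ satisfies
\[
\bigl|\mu(U_+\cap W)-\mu(U_-\cap W)\bigr|\le q^{\,2m-m\ell/(4k2^k)}.
\]
\end{lemma}

Connectivity does separate the two sets slightly, by an amount independent of $\ell$.

\begin{lemma}\label{lem:corr}
Let $F(x)$ be the indicator that $G(x)$ is connected, or the indicator that $s$ and $t$ lie in different components of $G(x)$. In both cases $|\Delta(F)|\ge2q^{-m}$.
\end{lemma}

The lemmas are proved in Sections~\ref{sec:disc} and~\ref{sec:corr}. Together they yield an explicit form of our lower bound.

\begin{theorem}\label{thm:explicit}
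Let $k\geq2$, let $q\ge\max\{36,4k\}$ be even, and let $n\ge50k^22^kq^2$. If $\ve\le q^{-q^2}$ and $f$ is one of $\conn_n$, $\stconn_n$, $\bip_n$, then
\[
\sR_{k,\ve}(f)\ge\frac{n\log q}{16\,k^2\,2^k}.
\]
\end{theorem}

\begin{proof}
Set $\ell=\lfloor(n/m-3)/k\rfloor$. Then $n\ge(k\ell+3)m$ and
\[
\ell\ge \frac{n}{2mk}\ge25k2^k.
\]
A protocol for $\conn_n$ computes the first function of Lemma~\ref{lem:corr}. A protocol for $\stconn_n$, with its output negated, computes the second.

A protocol for $\bip_n$ also computes the second function. Indeed, colour $Z_p$ with the parity of $p$. This extends to a proper $2$-colouring of $G(x)$ in which $s$ and $t$ have the same colour. Therefore $G(x)$ with the extra edge $st$ is bipartite exactly when $s$ and $t$ lie in different components.

So let a protocol of cost $b$ compute one of the two functions $F$ with error $\ve$, and let $\phi(x)$ be its acceptance probability. By Lemma~\ref{lem:corr},
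\[
|\Delta(\phi)|\ge|\Delta(F)|-\ve\ge q^{-m}.
\]
By Fact~\ref{fact:cyl}, $\phi$ is an average of sums of at most $2^b$ indicators of cylinder intersections. Lemma~\ref{lem:disc} then gives
\[
|\Delta(\phi)|\le2^b\,q^{\,2m-m\ell/(4k2^k)}.
\]
Comparing the two bounds and using $\ell/(4k2^k)\ge6$, we get
\[
b\ \ge\ \Bigl(\frac{\ell}{4k2^k}-3\Bigr)m\log q\ \ge\ \frac{\ell m\log q}{8k2^k}\ \ge\ \frac{n\log q}{16k^22^k}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the lower bound, let $q$ be the largest even integer not exceeding $n^{\delta/3}$. For large $n$ we have $q\ge\max\{36,4k\}$ and $50k^22^kq^2\le50(\log n)^2n^{1-\delta/3}\le n$. Also $q^{-q^2}\ge2^{-q^3}\ge2^{-n^\delta}$. So Theorem~\ref{thm:explicit} applies.

For the upper bound, player $1$ sees $E'=E_2\cup\dots\cup E_k$ and computes a spanning forest $T$ of $E'$. Write $T$ as a disjoint union of sets $T_j\subseteq E_j$ for $2\le j\le k$. Some $T_j$ has at most $(n-1)/(k-1)$ edges. Player $1$ announces this $j$, the set $T_j$, and whether $E'$ is bipartite, using $O((n\log n)/k)$ bits. Player $j$ now knows all of $T\cup E_1$, which has the same components as the input graph. If $E'$ is bipartite, every proper $2$-colouring of $T$ is also proper for $E'$. Hence the input is bipartite exactly when both $E'$ and $T\cup E_1$ are. In each case player $j$ can announce the answer.
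\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:error}]
Apply Theorem~\ref{thm:explicit} with $q$ the largest even integer not exceeding $\min\{\log(1/\ve),n\}^{1/3}$. Then $q^{-q^2}\ge2^{-q^3}\ge\ve$, and the other hypotheses hold once $n$ is large and $\ve$ is small in terms of $k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bpm}]
We use the usual reduction from $\stconn_{n+1}$. The left side has a copy of every vertex other than $t$, and the right side has a copy of every vertex other than $s$. Join the two copies of each vertex other than $s$ and $t$. For each edge $uv$ of the input, add the edges $u_{\rm left}v_{\rm right}$ and $v_{\rm left}u_{\rm right}$ whenever these copies exist, on the same forehead as $uv$.

A perfect matching is a bijection from the vertices other than $t$ to the vertices other than $s$ that sends each vertex to itself or to a neighbour. Iterating such a bijection from $s$ never repeats a vertex, so it reaches $t$. Conversely, an $s$--$t$ path gives such a bijection: move each vertex of the path other than $t$ one step forward, and fix the vertices off the path.
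\end{proof}

\subsection{Proof of Lemma~\ref*{lem:disc}}\label{sec:disc}

The two claims below hold for any finite group $\Gamma$ with $K$ irreducible representations. The first concerns three representations $A,B,C$, with $\Gamma$ acting diagonally on tensor products. It says that if $A$ is built from large irreducibles and forms an invariant vector with $C$, then $A$ and $B$ together are unlikely to be found in a small irreducible.

\begin{claim}\label{claim:mono}
Suppose that every irreducible constituent of $A$ has dimension at least $D'$. Let $\Lambda$ be a set of irreducibles of dimension at most $D$. Let $Q$ be the projector $(A\otimes B)[\Lambda]$, and let $P$ be the projector onto the invariant vectors of $A\otimes C$. Then, as operators on $A\otimes B\otimes C$,
\[
\|QP\|\le\sqrt K\cdot D/D'.
\]
\end{claim}

\begin{proof}
Decompose $A$ and $B$ into orthogonal sums of irreducibles $A_i$ and $B_j$. Both $P$ and $Q$ preserve each $A_i\otimes B_j\otimes C$ and restrict to the projectors of the same description there. We may therefore assume that $A$ and $B$ are irreducible, of dimensions $d_A\ge D'$ and $d_B$.

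Write $g_A$, $g_B$, $g_C$ for the action of $g\in\Gamma$ on the respective factor. We have $g_Ag_CP=P=Pg_Ag_C$, and $Q$ commutes with $g_C$. Hence
\[
PQP=P\,(g_Ag_C)^{-1}Q\,(g_Ag_C)\,P=P\,g_A^{-1}Q\,g_A\,P.
\]
For every $h\in\Gamma$ the projector $Q$ also commutes with $h_Ah_B$, so
\[
PQP=P\,\bigl((hg)_A\,h_B\bigr)^{-1}\,Q\,\bigl((hg)_A\,h_B\bigr)\,P.
\]
Average over independent uniform $g$ and $h$. The pair $(hg,h)$ is uniform in $\Gamma\times\Gamma$, which acts irreducibly on $A\otimes B$. Schur's lemma gives
\begin{equation}\label{eq:twirl}
PQP=\frac{\tr Q}{d_Ad_B}\,P,
\end{equation}
where the trace is taken on $A\otimes B$.

Let $N_\nu$ be the multiplicity of $\nu$ in $A\otimes B$. Since $\langle\chi_A\chi_B,\chi_\nu\rangle=\langle\chi_A,\chi_\nu\overline{\chi_B}\rangle$, this is also the multiplicity of $A$ in $\nu\otimes B^*$. Comparing dimensions, $N_\nu d_A\le d_\nu d_B$. By~\eqref{eq:twirl},
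\[
\|QP\|^2=\|PQP\|\le\sum_{\nu\in\Lambda}\frac{N_\nu d_\nu}{d_Ad_B}\le\sum_{\nu\in\Lambda}\frac{d_\nu^2}{d_A^2}\le\frac{KD^2}{(D')^2}.\qedhere
\]
\end{proof}

Now let $\rho$ be an irreducible representation of $\Gamma$ on a space $V$ of dimension $d$. Consider the tensor product of $2^k$ copies of $V$, indexed by $\{0,1\}^k$. For $S\subseteq\{0,1\}^k$, let $\pi_S(g)$ act as $\rho(g)$ on the factors in $S$ and as the identity on the others, and let $P_S=\E_g\pi_S(g)$. Let $T_j=\{\omega:\omega_j=0\}$, with complement $\overline T_j$, and define
\[
M_j=P_{T_j}P_{\overline T_j},\qquad M=M_1M_2\cdots M_k.
\]
The two factors of $M_j$ commute, so each $M_j$ is an orthogonal projector. The next claim shows that their product is a strong contraction.

\begin{claim}\label{claim:contract}
$\|M\|\le(k-1)\sqrt K\cdot d^{-1/(k-1)}$.
\end{claim}

\begin{proof}
Let $L=d^{1/(k-1)}$ and $S_j=T_1\cap\dots\cap T_j$. Define the projectors
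\[
Q_1=P_{S_1},\qquad Q_j=\pi_{S_j}\bigl[\{\nu:d_\nu<L^{j-1}\}\bigr]\quad(2\le j\le k).
\]
For every $j$, the isotypic components selected by $Q_j$ have types of dimension at most $L^{j-1}$. We have $M_1Q_1=M_1$. We also have $Q_k=0$, because $S_k$ is a single vertex, so that $\pi_{S_k}$ is a multiple of $\rho$, and $d=L^{k-1}$.

We first show that for $1\le j<k$,
\begin{equation}\label{eq:step}
\bigl\|Q_j\,M_{j+1}\,(I-Q_{j+1})\bigr\|\le\sqrt K/L.
\end{equation}
The operator $P_{\overline T_{j+1}}$ acts on factors outside $S_{j+1}$, so it commutes with $Q_{j+1}$. It has norm at most $1$, so it is enough to bound $\|Q_jP_{T_{j+1}}(I-Q_{j+1})\|$.

Let $A\subseteq V^{\otimes S_{j+1}}$ be the sum of the isotypic components whose types have dimension at least $L^j$, and let
\[
B=V^{\otimes(S_j\setminus T_{j+1})},\qquad C=V^{\otimes(T_{j+1}\setminus S_j)}.
\]
The range of $I-Q_{j+1}$ is $A\otimes B\otimes C$, tensored with the factors outside $S_j\cup T_{j+1}$. Since $S_j\cap T_{j+1}=S_{j+1}$, this range is invariant under both $\pi_{S_j}$ and $\pi_{T_{j+1}}$. On it, $Q_j$ and $P_{T_{j+1}}$ act as the projectors $Q$ and $P$ of Claim~\ref{claim:mono}, with $D=L^{j-1}$ and $D'=L^j$. This proves~\eqref{eq:step}.

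Now insert the projectors $Q_j$ into the product one at a time. Put
\[
Y_j=(M_1Q_1)(M_2Q_2)\cdots(M_jQ_j)\,M_{j+1}\cdots M_k.
\]
Then $Y_1=M$ and $Y_k=0$. The difference $Y_j-Y_{j+1}$ is the operator in~\eqref{eq:step} multiplied on both sides by products of projectors, so its norm is at most $\sqrt K/L$. Summing over $1\le j<k$ gives the claim.
\end{proof}

We apply Claim~\ref{claim:contract} to $\Gamma=S_m$ and the representation $\rho$ of Fact~\ref{fact:young}. Since $q\ge4k$ and $q\geq8$, we have $q^{m/(4k)}\ge q^q\ge k4^q$. Hence
\begin{equation}\label{eq:norm}
\|M\|\le k\,4^q\,q^{-m/(2k)}\le q^{-m/(4k)}.
\end{equation}

Fix $g\in S_m$, and let $x^0,x^1$ be independent uniform inputs. For each $j$ and $i$,
\[
\bigotimes_{\omega\in\{0,1\}^k}\rho\bigl(x_{j,i}^{\omega_j}\bigr)=\pi_{T_j}\bigl(x^0_{j,i}\bigr)\,\pi_{\overline T_j}\bigl(x^1_{j,i}\bigr).
\]
These $k\ell$ random operators are independent, and the one indexed by $(j,i)$ has expectation $M_j$. Their product in round-robin order is $\bigotimes_\omega\rho(w(x^\omega))$, which therefore has expectation $M^\ell$. It follows that
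\[
\E_{x^0,x^1}\prod_\omega\chi\bigl(g^{-1}w(x^\omega)\bigr)=\tr\Bigl(\rho(g^{-1})^{\otimes2^k}M^\ell\Bigr)\le d^{\,2^k}\|M\|^\ell.
\]
As $\chi$ is real, Fact~\ref{fact:box} gives, for every cylinder intersection $W$,
\begin{equation}\label{eq:char}
\Bigl|\E_x\bigl[\chi(g^{-1}w(x))\,\mathbf 1_W(x)\bigr]\Bigr|\le d\,\|M\|^{\ell/2^k}.
\end{equation}

Finally, substitute~\eqref{eq:young} into~\eqref{eq:delta}, and recall that $\sum_g|y(g)|=|\cR||\cC|$. This gives
\begin{align*}
\bigl|\mu(U_+\cap W)-\mu(U_-\cap W)\bigr|
&=\frac{d}{|\cR||\cC|}\,\Bigl|\sum_g y(g)\,\E_x\bigl[\chi(g^{-1}w(x))\mathbf 1_W(x)\bigr]\Bigr|\\
&\le d^2\,\|M\|^{\ell/2^k}&&\text{(by~\eqref{eq:char})}\\
&\le q^{\,2m-m\ell/(4k2^k)}&&\text{(by~\eqref{eq:norm} and $d\le q^m$).}
\end{align*}
\qed

\subsection{Proof of Lemma~\ref*{lem:corr}}\label{sec:corr}

The matchings of $G(x)$ form $m$ disjoint paths, and the path that starts at $z\in Z_{k\ell}$ ends at $w(x)(z)\in Z_0$. The rows of $Z_0$ and $Z_{k\ell}$ are connected. So the components of $G(x)$ correspond to those of a bipartite multigraph $H(w(x))$, defined as follows.

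For $h\in S_m$, the multigraph $H(h)$ has vertices $u_1,\dots,u_q$ for the rows of $Z_0$ and $v_1,\dots,v_q$ for the rows of $Z_{k\ell}$. For every point $z$ it has an edge between $v_{\row(z)}$ and $u_{\row(h(z))}$. The terminals $s$ and $t$ belong to $u_1$ and $u_2$.

We have $H(rc)=H(c)$ for $r\in\cR$. Regarding $F$ as a property of the multigraph, we get from~\eqref{eq:delta} that
\begin{equation}\label{eq:small}
\Delta(F)=\E_{c\in\cC}\bigl[\sgn(c)\,F(H(c))\bigr].
\end{equation}

Let $\sigma$ be a partition of the $2q$ vertices, with $|\sigma|$ blocks. Put $I_\sigma(H)=1$ if every edge of $H$ lies inside a block of $\sigma$, and $I_\sigma(H)=0$ otherwise. Call $\sigma$ a \emph{pairing} if each block consists of one $u$-vertex and one $v$-vertex. There are $q!$ pairings. The signs in~\eqref{eq:small} cancel for all other partitions.

\begin{claim}\label{claim:pair}
$\Delta(I_\sigma)=(q!)^{-q}$ if $\sigma$ is a pairing, and $\Delta(I_\sigma)=0$ otherwise.
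\end{claim}

\begin{proof}
A uniform $c\in\cC$ consists of independent uniform permutations $c_1,\dots,c_q$ of $[q]$, one for each column, and $\sgn(c)=\prod_i\sgn(c_i)$. The multigraph $H(c)$ is the union of the $q$ perfect matchings $\{v_au_{c_i(a)}:a\in[q]\}$.

Say that a permutation $\tau$ of $[q]$ \emph{respects} $\sigma$ if $v_a$ and $u_{\tau(a)}$ share a block for every $a$. By independence,
\[
\Delta(I_\sigma)=\Bigl(\frac1{q!}\sum_{\tau\text{ respects }\sigma}\sgn(\tau)\Bigr)^q.
\]
If $\sigma$ is a pairing, exactly one $\tau$ respects it. Since $q$ is even, the value is $(q!)^{-q}$.

Suppose that $\sigma$ is not a pairing. If no $\tau$ respects it, the sum is empty. Otherwise every block has equally many $u$-vertices and $v$-vertices, and so some block contains distinct vertices $v_a$ and $v_{a'}$. The map $\tau\mapsto\tau\circ(a\ a')$ is then a sign-reversing involution on the permutations that respect $\sigma$, and the sum is zero.
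\end{proof}

It remains to expand the two properties in terms of the functions $I_\sigma$. This is M\"obius inversion on the partition lattice, which we verify directly.

\begin{claim}\label{claim:mobius}
Let $\alpha(j)=(-1)^{j-1}(j-1)!$ for $j\ge1$, and $\beta(j)=(-1)^j(j-2)!$ for $j\ge2$. Then
\begin{align*}
\mathbf 1[H\text{ is connected}]&=\sum_\sigma\alpha(|\sigma|)\,I_\sigma(H),\\
\mathbf 1[u_1,u_2\text{ lie in different components of }H]&=\sum_{\sigma\text{ separates }u_1,u_2}\beta(|\sigma|)\,I_\sigma(H).
\end{align*}
\end{claim}

\begin{proof}
Let $H$ have $N$ components. The partitions $\sigma$ with $I_\sigma(H)=1$ correspond to the partitions of the set of components. When one more component is added to this set, a partition with $j$ blocks extends to $j$ partitions with $j$ blocks and one partition with $j+1$ blocks.

The first sum equals $\alpha(1)=1$ for $N=1$. It equals $0$ for every larger $N$, because $j\alpha(j)+\alpha(j+1)=0$.

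The second sum is $0$ if $u_1$ and $u_2$ lie in one component. Otherwise, start from their two components, for which the sum is $\beta(2)=1$. Adding the other components one at a time leaves it unchanged, because $j\beta(j)+\beta(j+1)=\beta(j)$.
\end{proof}

Every pairing has $q$ blocks and separates $u_1$ from $u_2$. By Claims~\ref{claim:pair} and~\ref{claim:mobius}, the two values of $\Delta(F)$ are
\[
-\frac{q!\,(q-1)!}{(q!)^q}\qquad\text{and}\qquad\frac{q!\,(q-2)!}{(q!)^q}.
\]
Both numerators are at least $2$, and $(q!)^q\le q^{m}$. Hence $|\Delta(F)|\ge2q^{-m}$ in both cases.
\qed

\end{document}
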